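\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}

\begin{document}
\title{\bf Local existence of closed MHD contact discontinuities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The existence theory of contact discontinuities in ideal compressible magnetohydrodynamics (MHD) assumes that the magnetic field is transversal to the interface. No interface that encloses a region has this property, because the magnetic flux through it is zero. We prove local existence and uniqueness for 2D planar flows in which the field has tangencies of arbitrary finite order with the interface. We need no Rayleigh--Taylor sign condition, no surface tension and no smallness of the jump. The solutions need not be piecewise smooth: at a contact of order $r\ge2$ the pressure, velocity and magnetic field are H\"older continuous with exponent $1/r$, and this exponent is sharp. In 3D we show, for a family of equilibria, that one line of tangency makes the linearized problem ill-posed when the heavier plasma lies on top.
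\end{abstract}

\section{Introduction}

\subsection{Contact discontinuities with a tangent magnetic field}

Planar flows of an ideal polytropic plasma are governed by
\begin{equation}\label{mhd}
\begin{gathered}
\p_t\rho+\dv(\rho v)=0,\qquad \rho Dv+\nabla q=(H\cdot\nabla)H,\qquad Dp+\gamma p\dv v=0,\\
DH=(H\cdot\nabla)v-H\dv v,\qquad \dv H=0 .
\end{gathered}
\end{equation}
Here $D=\p_t+v\cdot\nabla$, the vectors $v,H\in\mathbb R^2$ are the velocity and the magnetic field, $p$ is the pressure, and $q=p+\frac12|H|^2$. The density is
\[
\rho=m\,p^{1/\gamma},\qquad m=Ae^{-S/\gamma},\qquad A>0,\quad\gamma>1,
\]
where $S$ is the entropy. Thus $Dm=0$. We write $U=(p,v,H)$ and take $\bx=(x_1,x_2)\in\mathbb T^2$. The arguments are local, so they also apply in $\mathbb R^2$ to data that are constant outside a compact set.

A contact discontinuity is a curve $\Gamma(t)$ that moves with the plasma and across which only $S$ and $\rho$ jump:
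\begin{equation}\label{jump}
[p]=0,\qquad [v]=0,\qquad [H]=0\qquad\text{on }\Gamma(t).
\end{equation}
Morando, Trakhinin and Trebeschi \cite{MTT1,MTT2} proved local existence in 2D under two hypotheses. The first is the Rayleigh--Taylor sign condition on the jump of the normal derivative of the pressure. The second is transversality,
\begin{equation}\label{trans}
H_N:=H\cdot N\neq0\quad\text{at every point of the interface},
\end{equation}
where $N$ is the normal. They asked whether the sign condition is necessary and what happens in 3D. Trakhinin and Wang \cite{TW} treated the problem with surface tension. Wang and Xin \cite{WX} removed the sign condition in both 2D and 3D, with no loss of derivatives. All these results assume \eqref{trans}, and in \cite{WX} it is the mechanism that suppresses the Rayleigh--Taylor instability.

If $\Gamma$ is the boundary of a bounded connected region and is itself connected, then $\int_\Gamma H_N=0$ and \eqref{trans} is impossible. The theory therefore excludes bubbles, clouds and supernova remnants, which are among its motivating examples. At a zero of $H_N$ the rank of the boundary matrix drops from four to two on each side. Problems of variable multiplicity are understood only in special cases, even for linear systems; see \cite{NT,Sec}. In plasma physics, currents are expected to concentrate on the field lines that graze a dense body \cite{DFR,LW}. We know of no earlier existence theorem that allows such lines for \eqref{mhd}, \eqref{jump}.

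\subsection{Reduced problem in flux coordinates}\label{ss:flux}

Suppose that $H_1>0$ locally. Write $H=(\p_2\psi,-\p_1\psi)$ with $D\psi=0$, and use the coordinates $x=x_1$, $y=\psi$. The field lines are graphs $x_2=h(t,x,y)$. Put
\[
u=v_1,\qquad \theta=h_x,\qquad J=h_y,\qquad \tau=(1,\theta),\qquad \varpi=p^{1/\gamma}J .
\]
Then $H=\tau/J$, $H\cdot\nabla=J^{-1}\p_x$, $D=\p_t+u\p_x$ and $Dh=v_2$. It follows that
\begin{equation}\label{kin}
\theta_y=J_x,\qquad \p_xv_2-\theta u_x=D\theta,\qquad \p_yv_2-\theta u_y=DJ .
\end{equation}
For later use we add a force $\rho f$ to the momentum equation. The remaining equations become
\begin{equation}\label{dyn}
D\varpi+\varpi u_x=0,\qquad \rho\,\tau\cdot(Dv-f)+p_x=0,\qquad \rho J(Dv_2-f_2)+q_y=\p_xH_2 .
\end{equation}
By the first of them there is a function $a$ with
\[
a_x=\varpi,\qquad Da=0 .
\]
The pair $(a,y)$ labels the particles, and $m$ is a function of $(a,y)$. In these coordinates we use $(p,v,q,\theta)$ as an equivalent set of unknowns and denote it also by $U$.

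\subsection{Main result and discussion}

Let $\Gamma_0$ be a smooth compact embedded curve that separates $\mathbb T^2$ into two open sets $\Omega^\pm$. Let $(U_0,S_0)$ be smooth in each of $\overline{\Omega^\pm}$, with $p_0>0$ and $\dv H_0=0$.

\begin{definition}
The data are compatible up to order $K$ if the functions $D^jU|_{t=0}$, $0\le j\le K$, computed from \eqref{mhd} in $\Omega^\pm$, are continuous across $\Gamma_0$.
\end{definition}

For example, if $U_0$ is smooth on $\mathbb T^2$ and constant near $\Gamma_0$, the data are compatible to all orders for every $S_0$.

\begin{definition}\label{d:reg}
A solution of \eqref{mhd} on $[0,T]\times\mathbb T^2$ is regular if the following hold. The function $U$ is continuous and belongs to $W^{1,1}$, $p>0$, and $S$ is bounded. The first equation holds weakly and the others hold almost everywhere. Every point has a neighbourhood in which either $(U,S)$ is Lipschitz, or $H\ne0$ and the $L^2$ norms of $DU$ and $(H\cdot\nabla)U$ on field lines are essentially bounded.
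\end{definition}

For $P\in\Gamma_0$ let $r(P)-1$ be the order of vanishing of $H_N|_{\Gamma_0}$ at $P$. Thus $r(P)$ is the order of contact of $\Gamma_0$ with the field line through $P$. It equals $1$ at a transversal point and $2$ at a generic tangency.

\begin{theorem}\label{t1}
Assume that $H_0\neq0$ on $\Gamma_0$ and that $r_*=\max_{\Gamma_0}r$ is finite. Let the data be compatible up to order $K=28(r_*+1)^2$. Then there is $T>0$ such that \eqref{mhd} has a unique regular solution on $[0,T]\times\mathbb T^2$ with these data. It has the following properties.
\begin{enumerate}
\item[(i)] The velocity generates a flow of homeomorphisms $\eta(t,\cdot)$, and $S=S_0\circ\eta^{-1}$. The interface $\Gamma(t)=\eta(t,\Gamma_0)$ is a Lipschitz curve. The function $U$ is H\"older continuous with exponent $1/\max(r_*,2)$. In particular \eqref{jump} holds. The conservation laws of mass, momentum and energy hold weakly.
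\item[(ii)] Let $P$ be a tangency point, and normalize $\psi$ to vanish on its trajectory. Near this trajectory, in the $L^2$ norm of the field line $\psi=y$,
\[
\|DU\|+\|(H\cdot\nabla)U\|+\|\nabla q\|+\|\nabla(H/|H|)\|\le C,\qquad \|\nabla U\|\le C|y|^{1/r(P)-1}.
\]
\end{enumerate}
The time $T$ depends only on $\Gamma_0$, on $H_N|_{\Gamma_0}$, on lower bounds for $p_0$ and for $|H_0|$ on $\Gamma_0$, and on bounds for finitely many derivatives of the data.
\end{theorem}

The limited regularity belongs to the problem and not to the method.

\begin{theorem}\label{t2}
In Theorem \ref{t1}, let $r(P)\ge2$ and $[S_0](P)\ne0$, and put $P(t)=\eta(t,P)$. If $H(t,P(t))\cdot P''(t)\neq0$ at some time $t$, then $p(t,\cdot)$ is not H\"older continuous near $P(t)$ with any exponent larger than $1/r(P)$. This happens for some data in which $\Gamma_0$ is a circle, $S_0$ is piecewise constant, and $U_0$ is smooth and constant near $\Gamma_0$.
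\end{theorem}

Thus the velocity field need not be Lipschitz, and we cannot differentiate the equations repeatedly along the flow. The proof uses three ideas in place of this.

First, we work in a frame that preserves the field lines and follows the plasma only on the interface. We differentiate only in time in this frame. Second, the time derivatives are estimated through the linearized equations for the displacement. The high derivatives of the frame cancel after we subtract a Taylor polynomial, and this leaves room for a large fixed loss of derivatives. Third, space derivatives are recovered from an elliptic system for $(q,\theta)$ and a one-dimensional hyperbolic system on each field line. The latter gives $|a_y|\lesssim|y|^{1/r-1}$. This singularity is exactly compensated by the slope $|y|^{1-1/r}$ of the interface relative to the field, so the frame stays Lipschitz.

The use of the Lagrangian structure and of Cauchy's formula for contact discontinuities is due to Wang and Xin \cite{WX}. The variational principle is classical \cite{New}. Our good unknown is a form of Alinhac's \cite{Al}, and the Taylor splitting is an elementary substitute for paralinearization \cite{Bo}. The uniqueness proof adapts the relative energy method \cite{Da}. Its multiplier differs from $D$ by a field-aligned vector, as in Trakhinin's secondary symmetrization \cite{Tr}.

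We have not tried to optimize $K$. Tangencies of infinite order and zeros of $H$ on the interface are not covered. The nonlinear 3D problem with tangencies remains open. Appendix A shows that in 3D a sign condition is needed already for the linearized problem, as was conjectured in \cite{MTT2} for transversal fields, where it later turned out to be unnecessary.

In Section \ref{s2} we construct smooth approximate solutions and localize them. Sections \ref{s3} and \ref{s4} prove a uniform estimate, first for time derivatives and then for space derivatives. Section \ref{s5} contains the proofs of Theorems \ref{t1} and \ref{t2}.

\section{Compatibility conditions and approximate solutions}\label{s2}

Throughout, $n=14(r_*+1)^2$, so that $K=2n$.

\subsection{Smoothing the jump}

Put $\eta_j=D^{j-1}v|_{t=0}$ for $1\le j\le K$. Cauchy's formula
\[
(p^{-1/\gamma}H)\circ\eta=p_0^{-1/\gamma}(H_0\cdot\nabla)\eta
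\]
holds for the formal power series in $t$ on each side of $\Gamma_0$. By compatibility, $\eta_j$ and $(H_0\cdot\nabla)\eta_j$ are continuous, so $H_N[\p_N\eta_j]=0$. The zeros of $H_N$ are isolated, and hence $\eta_j\in C^1$. The locally defined flux function $\psi_0$ is also $C^1$, and $p_0$ is continuous.

Let $\mathfrak n$ be the signed distance to $\Gamma_0$, positive in $\Omega^+$. Let $\mathsf K$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. If $g$ is piecewise smooth, with smooth extensions $g^\pm$ from $\Omega^\pm$, set
\[
g_\e=g^-+(g^+-g^-)\,\mathsf K(\mathfrak n/\e).
\]
We say that an $\e$-dependent smooth function belongs to $\cS^l$ if all its derivatives are uniformly bounded outside the transition zone $|\mathfrak n|\le\e$, and in this zone
\[
|\p_{\rm tan}^i\p_{\mathfrak n}^jg|\le C_{ij}(1+\e^{l-j}).
\]
The classes $\cS^0$ and $\cS^1$ are closed under products and under composition with smooth functions. Differentiation maps $\cS^l$ into $\cS^{l-1}$ for $l\ge1$. Let $m_\e,p_\e,\psi_\e,\eta_{j,\e}$ be obtained in this way from $m_0,p_0,\psi_0,\eta_j$, and let $H_\e=(\p_2\psi_\e,-\p_1\psi_\e)$. Then
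\[
m_\e\in\cS^0,\qquad p_\e,H_\e\in\cS^1,\qquad \psi_\e,\eta_{j,\e}\in\cS^2 .
\]

To retain compatibility we introduce a force. Consider the map
\[
\eta^\e=\bx+\sum_{j=1}^K\frac{t^j}{j!}\,\eta_{j,\e}
\]
and the fields that it carries:
\[
p=p_\e(\det\nabla\eta^\e)^{-\gamma},\qquad H=(\det\nabla\eta^\e)^{-1}(H_\e\cdot\nabla)\eta^\e,\qquad \rho=m_\e p^{1/\gamma}.
\]
Express $Dv+\rho^{-1}(\nabla q-(H\cdot\nabla)H)$ for this motion as a function of $t$ and the initial position. Let $\sum_{j\le K-2}t^jf_{j,\e}$ be its Taylor polynomial at $t=0$. Then $f_{j,\e}\in\cS^0$, and $f_{j,\e}=0$ outside the transition zone.

The approximate problem is \eqref{mhd} with the force $\rho f$, where
\[
f=\sum_{j\le K-2}t^jf_j,\qquad \Theta=(m,f_0,\dots,f_{K-2}),\qquad D\Theta=0 .
\]
Its data are $U=(p_\e,\eta_{1,\e},H_\e)$ and $\Theta=(m_\e,f_{0,\e},\dots,f_{K-2,\e})$. This is a symmetrizable hyperbolic system with smooth data. It has a local smooth solution, which continues as long as its Lipschitz norm stays bounded and its values stay in a compact part of the state space. The speed of propagation is finite and Lipschitz solutions are locally unique; see \cite{Ma}. By induction on the order, $\eta^\e$ is the Taylor polynomial of degree $K$ of the flow of this solution.

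\subsection{Localization}

Fix $P\in\Gamma_0$ and write $r=r(P)$. After a rigid motion and a Galilean transformation we may assume that
\[
P=0,\qquad v_0(0)=0,\qquad \psi_0(0)=0,\qquad H_1(0)>0,
\]
and that $\Gamma_0$ is a graph $x_2=\varphi_0(x_1)$ near $0$. Choose a smooth function $\varphi$ on $[-1,1]$ with $|\varphi|\le1/2$, such that $\varphi(s)=\psi_0(s,\varphi_0(s))$ near $0$ and
\[
|\varphi'(s)|\asymp|s|^{r-1}.
\]
Let $\zeta$ be a cut-off that equals $1$ on the ball $B_1$ and is supported in $B_2$. For $\e\ll R\ll1$ we replace each of $g_\e=m_\e,p_\e,\psi_\e,\eta_{j,\e}$ by
\[
\bar g+\zeta(\bx/R)(g^--\bar g)+\zeta(4\bx/R)(g^+-g^-)\,\mathsf K(\mathfrak n/\e).
\]
Here $\bar m=m_0^-(0)$, $\bar p=p_0(0)$, $\bar\eta_j=0$, and $\bar\psi$ is the linear part of $\psi_0$ at $0$. We compute the force from these functions as before. The result is a problem in $\mathbb R^2$ whose data agree with the previous ones in $B_{R/4}$ and are constant outside $B_{2R}$. Its transition zone lies in $B_{R/2}$. With $\bar U=U_0(0)$, we have at $t=0$
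\begin{equation}\label{small0}
|U-\bar U|\lesssim R,\qquad |\nabla U|\lesssim1,\qquad m\asymp1,\qquad |\nabla m|\lesssim R^{-1}+\e^{-1}1_{\{|\mathfrak n|\le\e\}},
\end{equation}
with constants independent of $R$ and $\e$. The curve $\psi=\varphi(x_1)$ at $t=0$ is smooth, does not depend on $\e$, and coincides with $\Gamma_0$ in $B_{R/2}$.

Until the end of Section \ref{s4} we study the smooth solution of this localized problem. The radius $R$ is small and fixed. We take $T\ll R$, so that the solution is constant outside $B_{3R}$.

\subsection{A frame attached to the interface}

Let $\chi(t,s)$ be the $x$-coordinate of the particle that starts at $(x,y)=(s,\varphi(s))$. We use the coordinates
\[
(t,s,y),\qquad x=\chi(t,s),\qquad (s,y)\in Q=(-1,1)^2 .
\]
It is essential that $\chi$ does not depend on $y$. The interface becomes the fixed curve $\Sigma=\{y=\varphi(s)\}$, and $U-\bar U$ has compact support in $Q$. From now on $\p_t$ is taken at fixed $(s,y)$. Then
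\[
D=\p_t+e\p_x,\qquad \p_x=\chi_s^{-1}\p_s,\qquad e=u-\chi_t,\qquad e|_\Sigma=0 .
\]
We normalize $a(0,0,y)=0$ and note that
\begin{equation}\label{pot}
\chi_t=u|_\Sigma,\quad a_t=-e\varpi,\quad a_s=\chi_s\varpi,\quad h_t=v_2-e\theta,\quad h_s=\chi_s\theta,\quad h_y=J .
\end{equation}
In particular $a$ is independent of $t$ on $\Sigma$.

Define
\[
\omega(y)=(|y|+\e)^{1/r-1},\qquad \ell(y)=\e\,\omega(y),\qquad d(s,y)=\Big|\int_{\varphi(s)}^y\omega\Big| .
\]
A \emph{layer} is a set $\Lambda=\{|y-\varphi(s)|\le C\e\}$ with $C$ independent of $\e$. The transition zone lies in a layer. We use three elementary facts.
\begin{enumerate}
\item[(G1)] $|\varphi'|\,\omega(\varphi)\lesssim1$. Hence $d$ is uniformly Lipschitz in $s$.
\item[(G2)] $d\lesssim\ell$ on every layer, and every set $\{d\le C\ell\}$ lies in a layer. Indeed, $\omega(y')/\omega(y)$ lies between the two numbers $(1+|y-y'|/\e)^{\pm(1-1/r)}$.
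\item[(G3)] On a layer, $\ell\asymp\e(|s|+\e^{1/r})^{1-r}\lesssim\e^{1/r}$. Hence $|\varphi^{(j)}|\lesssim\e\ell^{-j}$ there for $j\ge1$, and the sections $y={\rm const}$ of a layer have length $\lesssim\ell(y)$.
\end{enumerate}

\begin{lemma}\label{l:init}
{\rm(a)} For $j\le K-4$, at $t=0$, the function $\p_t^j\chi$ is smooth uniformly in $\e$, $\p_t^j(U,e)\in\cS^1$, and $\p_t^j\Theta\in\cS^0$.

{\rm(b)} Write $\Theta=\widehat\Theta(a,y)$. There is a layer $\Lambda$ such that for every $j$, at $a=a(0,s,y)$,
\[
|\p_a^j\widehat\Theta|\lesssim1+\ell^{-j}1_\Lambda,\qquad |\p_a^j\p_y\widehat\Theta|\lesssim1+\omega\,\ell^{-j-1}1_\Lambda .
\]
\end{lemma}

\begin{proof}
(a) The Taylor coefficients of $\chi$ are restrictions of components of the $\eta_{j,\e}$ to a fixed smooth curve. In the transition zone this curve is $\Gamma_0$, so they are uniformly smooth. Now use the initial position as the space variable. The Taylor coefficients of $U$, of $e$, and of the coefficients of the vector field $\p_x=H_1^{-1}H\cdot\nabla$ belong to $\cS^1$. Those of $e$ vanish on $\Gamma_0$ in the transition zone, and so they are $O(\e)$ there together with their tangential derivatives. Therefore $D-e\p_x$ preserves series with coefficients in $\cS^0$, and also series with coefficients in $\cS^1$.

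(b) In the transition zone use the variables $x_1$ and $\tilde x_2=(x_2-\varphi_0(x_1))/\e$. Functions in $\cS^0$ have bounded derivatives of all orders in these variables. We have
\[
\p_a=p^{-1/\gamma}H\cdot\nabla=b_1\p_{x_1}+b_2\p_{\tilde x_2},\qquad b_1\in\cS^0,\qquad b_2+\e^{-1}\varphi'(x_1)\,p_0^{-1/\gamma}\big|_{\Gamma_0}\in\cS^0 .
\]
By (G3), derivatives of order $i$ of $b_2$ are $O(\ell^{-1-i})$. Thus every application of $\p_a$ costs at most a factor $\ell^{-1}$. The $y$-derivative at fixed $a$ equals $J\p_{x_2}-a_y\p_a$. Here $a_y=\int_0^x\varpi_y$ is bounded and $\p_aa_y=\varpi_y/\varpi\in\cS^0$. Since $\omega/\ell=\e^{-1}\gtrsim\ell^{-1}$, the second estimate follows. Outside the zone all these derivatives are bounded.
\end{proof}

\section{Linearized problem and estimate of time derivatives}\label{s3}

\subsection{Norms and statement of the uniform estimate}

For a function of $t\in[0,T]$, where $T\le1$, put
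\[
|g|_j^2=\sum_{i<j}|\p_t^ig(0)|^2+\int_0^T|\p_t^jg|^2dt .
\]
With constants independent of $T$,
\begin{equation}\label{gain}
\sup_t|\p_t^ig|\lesssim|g|_j\quad(i<j),\qquad |g|_{j-1}\lesssim\sum_{i<j-1}|\p_t^ig(0)|+\sqrt T\,|g|_j .
\end{equation}
For $j\ge1$ this is an algebra norm, and composition with a smooth function is bounded and Lipschitz on bounded sets. If $X$ is a space of functions of the space variables, $\|g\|_{X,j}$ denotes the norm in $X$ when the values of $g$ are measured by $|\cdot|_j$. Let
\[
\sigma=\frac1{4r},\qquad \cX=C^\sigma_yL^2_s,
\]
and define
\[
\cN_j=\sup_Q\big(|\chi_s|_j+\omega^{-1}|a_y|_j\big)+\|(U_s,q_y,\theta_y)\|_{\cX,j}+\sup_y\,\omega^{-1}\|U_y\|_{L^2_s,\,j-1}.
\]

\begin{proposition}\label{p:main}
If $R$ is small enough, there is a constant $C_*$ with the following property. For every $M$ there is $T(M)>0$ such that $T\le T(M)$ and $\cN_n\le M$ imply $\cN_n\le C_*$. None of $R$, $C_*$, $T(M)$ depends on $\e$.
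\end{proposition}

The proof occupies this section and the next. We assume that $\cN_n\le M$. Constants denoted by $C_0$ are independent of $\e$, $M$ and $T$, but may depend on $R$. Constants $C_M$ may depend on $M$ as well. We decrease $T(M)$ finitely many times, so that $\sqrt T\,C_M$ is small whenever this is needed.

If $g$ is bounded and $\|g_y\|_{L^1_s}\lesssim\omega$, then
\begin{equation}\label{emb}
\|g(\cdot,y)-g(\cdot,y')\|_{L^2_s}\lesssim|y-y'|^{1/(2r)} .
\end{equation}
By (G3), this applies to functions in $\cS^0$. Lemma \ref{l:init}(a) and \eqref{pot} therefore show that all initial values occurring in $\cN_n$ are bounded by $C_0$. By \eqref{gain},
\begin{equation}\label{low}
\cN_{n-1}\le C_0 .
\end{equation}
Integration in $s$ gives $\|U\|_{C_y^\sigma L^\infty_s,\,j}\lesssim1+\cN_j$. We may assume that $\frac12\le\chi_s\le2$ and $|U-\bar U|+|e|\lesssim R$ on $[0,T]$.

\begin{lemma}\label{l:theta}
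There is a layer $\Lambda$, independent of $M$, such that for $j=n-1$ and $j=n$ the following holds. If $|\chi_s|_j+|U|_j+\omega^{-1}|a_y|_j\le M'$ on $Q$, then
\[
|a_t|_{j-1}\le C(M')\,d,\qquad |\Theta|_j\le C(M'),\qquad |\Theta_s|_j+\omega^{-1}|\Theta_y|_j\le C(M')(1+\ell^{-1}1_\Lambda).
\]
Consequently $\|\Theta\|_{\cX,j}\le C(M')$, and $G=|\Theta_s|_j+\omega^{-1}|\Theta_y|_j$ satisfies
\[
\int G\,ds+d\,G\le C(M').
\]
\end{lemma}

\begin{proof}
The first bound follows by integrating $a_{ty}$ from $\Sigma$, where $a_t=0$. Write $a(t,s,y)=a(0,s',y)$. Then $|s'-s|\le TC_Md(s,y)$, and (G1) gives $d(s',y)\ge\frac12d(s,y)$.

Suppose that for some $t$ the point $(s',y)$ lies in the layer of Lemma \ref{l:init}. By (G2), $d(s,y)\lesssim\ell(y)$ and $(s,y)$ lies in a fixed larger layer. In the chain rule for the time derivatives of $\widehat\Theta(a,y)$, every $a$-derivative of $\widehat\Theta$ costs $\ell^{-1}$. It comes with a time derivative of $a$, which is $O(d)=O(\ell)$. If $(s',y)$ never lies in that layer, all derivatives of $\widehat\Theta$ are bounded. The same argument applies to $\Theta_s=\widehat\Theta_aa_s$ and $\Theta_y=\widehat\Theta_y+\widehat\Theta_aa_y$. The last assertions follow from (G2), (G3) and \eqref{emb}.
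\end{proof}

\subsection{The linearized equations}

Let $\Phi=(\chi,h,a)$ be any smooth triple in which $\chi$ is independent of $y$ and $\chi_s,h_y,a_s>0$. Define
\begin{gather*}
J=h_y,\quad \theta=h_s/\chi_s,\quad \varpi=a_s/\chi_s,\quad c=-a_t/a_s,\quad D=\p_t+c\,\p_s,\\
v=D(\chi,h),\quad p=(\varpi/J)^\gamma,\quad H=\tau/J,\quad \Theta=\widehat\Theta(a,y),\quad \mu=ma_s .
\end{gather*}
For our solution these are the previous quantities, and $c=e/\chi_s$. Always $\mu_t+(c\mu)_s=0$, so
\[
\mathfrak f:=\mu(Dv-f)=\p_t(\mu v)+\p_s(c\mu v)-\mu f .
\]
The momentum equations in \eqref{dyn} take the form $\mathcal F(\Phi)=0$, where
\begin{equation}\label{F}
\mathcal F(\Phi)=\big(\tau\cdot\mathfrak f+Jp_s,\ \ \mathfrak f_2+\p_y(\chi_sq)-\p_sH_2\big).
\end{equation}
The good unknown associated with a variation $\dot\Phi$ is
\[
z=\mathsf P\dot\Phi:=\big(\dot\chi-\dot a/\varpi,\ \ \dot h-\theta\dot\chi\big).
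\]
Let $\|\cdot\|$ be the norm of $L^2(Q)$. The energy space $E$ is the closure of $C_c^\infty(Q;\mathbb R^2)$ in the norm
\[
\|z\|_E^2=\|z\|^2+\|z_s\|^2+\|\p_yz_2\|^2 .
\]
It does not control $\p_yz_1$.

\begin{lemma}\label{l:lin}
At our solution, $\mathcal F'(\Phi)=\mathcal L\mathsf P$, where
\[
\mathcal Lz=\p_t(\mathsf Az_t+\mathsf Bz)-\mathsf B^*z_t+\mathsf Cz .
\]
The operators $\mathsf A:L^2\to L^2$, $\mathsf B:E\to L^2$ and $\mathsf C:E\to E^*$ are bounded by $C_M$, together with their time derivatives up to order $n-2$. Both $\mathsf A$ and $\mathsf C$ are symmetric, and for some $c_0>0$
\[
(\mathsf Az,z)\ge c_0\|z\|^2,\qquad \langle\mathsf Cz,z\rangle\ge c_0\|z\|_E^2-C_M\|z\|^2 .
\]
\end{lemma}

\begin{proof}
Regard the position $\eta=(\chi,h)$ as a function of $(t,a,y)$. Then $\eta_a=\tau/\varpi$ and $\det\nabla\eta=p^{-1/\gamma}$. Put
\[
\mathcal V(\eta)=\int\Pi(\eta_a,\det\nabla\eta)\,da\,dy,\qquad \Pi(b,j)=\frac{j^{1-\gamma}}{\gamma-1}+\frac{|b|^2}{2j}.
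\]
The function $\Pi$ has a positive definite Hessian, and $\Pi_b=H$, $\Pi_j=-q$. Let $\mathsf Mz=z_1\tau+(0,z_2)$. For a test function $z'$,
\[
\langle\mathcal F(\Phi),z'\rangle=\int\big(m(\eta_{tt}-f)+\mathcal V'(\eta)\big)\cdot\mathsf Mz'\,da\,dy .
\]
The variation of $\eta$ at fixed $(a,y)$ is $\xi=(\dot\chi,\dot h)-\dot a\,\eta_a=\mathsf Mz$. The functions $m$ and $f$ do not vary at fixed $(a,y)$. The residual vanishes at a solution, so with $\xi'=\mathsf Mz'$,
\[
\langle\mathcal F'(\Phi)\dot\Phi,z'\rangle=\int\mu\,D^2\xi\cdot\xi'\,ds\,dy+\mathcal V''[\xi,\xi'].
\]
By \eqref{kin}, the variation of $(\eta_a,\det\nabla\eta)$ is
\[
\mathsf Qz=\varpi^{-1}\big(\p_x(\mathsf Mz),\ \p_x(Jz_1)+\p_yz_2\big).
\]
The second variation of the determinant contributes $-\int q\,(d\xi_1\wedge d\xi_2'+d\xi_1'\wedge d\xi_2)$. We insert $\xi_2=z_2+\theta z_1$ and integrate by parts. This gives
\begin{equation}\label{hess}
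\mathcal V''[\xi,\xi']=\int\Pi''[\mathsf Qz,\mathsf Qz']\,a_s\,ds\,dy+\int dq\wedge\big(z_1\,dz_2'+z_1'\,dz_2+z_1z_1'\,d\theta\big).
\end{equation}
Next, $D\xi=\mathsf Mz_t+\mathsf Gz$, where $\mathsf Gz=\mathsf M_tz+c\,\p_s(\mathsf Mz)$. For $z'$ independent of $t$,
\[
\int\mu\,D^2\xi\cdot\xi'=\frac{d}{dt}\int\mu\,D\xi\cdot\mathsf Mz'-\int\mu\,D\xi\cdot\mathsf Gz' .
\]
We obtain the stated formula with
\[
\mathsf A=\mu\mathsf M^{T}\mathsf M,\qquad \mathsf B=\mu\mathsf M^T\mathsf G,\qquad \langle\mathsf Cz,z'\rangle=\mathcal V''[\xi,\xi']-\int\mu\,\mathsf Gz\cdot\mathsf Gz' .
\]

The only unbounded coefficients are $U_s$, $q_y$ and $\theta_y$. They are bounded in $L^\infty_yL^2_s$ with their time derivatives, and each multiplies an undifferentiated component of $z$ or $z'$. Since
\[
\|z\|_{L^2_yL^\infty_s}^2\lesssim\|z\|\,\|z_s\|,
\]
these terms are bounded on $E$ and are of lower order. The remaining part of \eqref{hess} controls $\|z_s\|^2+\|\p_yz_2\|^2$. The principal part of $\int\mu|\mathsf Gz|^2$ is absorbed because $|c|\lesssim R$.
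\end{proof}

A Rayleigh--Taylor term could only come from the last integral in \eqref{hess}. In two dimensions this integral is of lower order, whatever the position of the interface.

\subsection{Estimation of time derivatives}

Let
\[
\nu=n-3,\qquad k=2\nu-3=2n-9 .
\]
The next lemma bounds about twice as many time derivatives as $\cN_n$ contains, but in a weak norm.

\begin{lemma}\label{l:high}
We have $\sup_t\int_Q|s|^r\,|\p_t^kU|\,ds\,dy\le C_M$.
\end{lemma}

\begin{proof}
Superscripts in parentheses denote time derivatives. Fix $t_0$. Let $\Phi^\flat$ be the Taylor polynomial of $\Phi$ of degree $\nu$ at $t_0$, and let $\Phi^\sharp=\Phi-\Phi^\flat$. The operator $\mathcal F$ is of second order in time, so
\[
\mathcal F(\Phi^\flat)=-\mathcal L\mathsf P\Phi^\sharp+O\big((t-t_0)^{2\nu-2}\big).
\]
Therefore
\begin{equation}\label{para}
\p_t^k\big(\mathcal L\mathsf P\Phi^\sharp\big)\big|_{t=t_0}=\mathcal R(t_0):=-\p_t^k\mathcal F(\Phi^\flat)\big|_{t=t_0}.
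\end{equation}

\emph{Step 1: $\mathcal R$ and $\p_t\mathcal R$ are bounded by $C_M$ in $E^*$.} Let $g$ be one of $U$, $\tau$, $J$, $H_2$, $\chi_sq$, $\mu v$, $c\mu v$, $\mu f$. It is a smooth function of $t$, of $\widehat\Theta(a,y)$, and of the first derivatives of $\Phi$ other than $a_y$. Put
\[
g^{[l]}(t_0)=\p_t^lg(\Phi^\flat)\big|_{t=t_0}.
\]
This is the chain rule expansion of $\p_t^lg$ with all terms containing some $\Phi^{(i)}$, $i>\nu$, deleted. By \eqref{pot} and the proof of Lemma \ref{l:theta}, $g^{[l]}$ and its time derivative are bounded by $C_M$ for $l\le k+1$. Moreover $g^{[l]}=g^{(l)}$ for $l\le\nu-1$.

The second component of $\mathcal R$ thus has the form $g_0+\p_sg_1+\p_yg_2$ with bounded $g_i$. It is tested against $z_2\in H^1$. The first component is a linear combination of the terms
\[
\tau^{[j]}\cdot\mathfrak f^{[k-j]}+J^{[j]}\p_sp^{[k-j]},\qquad \mathfrak f^{[l]}=(\mu v)^{[l+1]}+\p_s(c\mu v)^{[l]}-(\mu f)^{[l]} .
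\]
If $j\le\nu-1$, the first factors are the true derivatives $\tau^{(j)}$, $J^{(j)}$. They are bounded in $L^\infty_yH^1_s$ and hence are multipliers of $L^2_yH^1_s$. The second factors lie in $L^\infty+\p_sL^\infty$. If $j\ge\nu$, then $k-j\le\nu-3$. The second factors are then true derivatives of $\mathfrak f=\mu(v_t+cv_s-f)$ and of $p_s$, which are bounded in $L^2$, and the first factors are bounded. The same reasoning applies after one more time derivative.

\emph{Step 2: the energy estimate.} Define
\[
z^l(t_0)=\p_t^l(\mathsf P\Phi^\sharp)\big|_{t=t_0}=\sum_{i=\nu+1}^l\binom li\mathsf P^{(l-i)}\Phi^{(i)}(t_0).
\]
These functions vanish for $l\le\nu$. They have compact support in $Q$. Indeed, $\Phi_t=0$ for large $|s|$, while for large $|y|$ the operator $\mathsf P$ is constant and annihilates $\Phi^{(i)}$, $i\ge1$. Pascal's rule gives, for $l\ge\nu$,
\begin{equation}\label{shift}
\p_tz^l=z^{l+1}+\varrho^l,\qquad \varrho^l=-\binom l\nu\mathsf P^{(l-\nu)}\Phi^{(\nu+1)} .
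\end{equation}
For $l\le k+1$, both $\varrho^l$ and $\p_t\varrho^l$ are bounded by $C_M$ in $E$. Here we use $\nu+2=n-1$, the identities \eqref{pot}, the bounds on $U_s$ and $\theta_y$, and $\chi_y=0$.

By the Leibniz rule, \eqref{para} reads
\begin{multline*}
\sum_{j\ge0}\binom{k+1}j\big(\mathsf A^{(j)}z^{k+2-j}+\mathsf B^{(j)}z^{k+1-j}\big)\\
+\sum_{j\ge0}\binom kj\big(\mathsf C^{(j)}z^{k-j}-\mathsf B^{*(j)}z^{k+1-j}\big)=\mathcal R .
\end{multline*}
Only indices $j\le\nu-2$ occur. Put $z=z^k$ and
\[
\mathcal E=\|z_t\|^2+\sum_{l\le k}\|z^l\|_E^2 .
\]
In the terms with $j=0$, and wherever $z^{k+1}$ occurs, we use \eqref{shift}. The result is
\[
\mathsf Az_{tt}+(\mathsf B-\mathsf B^*)z_t+\mathsf Cz=\mathcal G_1+\mathcal G_2 .
\]
The source $\mathcal G_1$ contains the remaining terms of the first sum. The source $\mathcal G_2$ contains $\mathcal R$ and the remaining terms of the second sum. By Step 1, \eqref{shift} and Lemma \ref{l:lin},
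\[
\|\mathcal G_1\|+\|\p_t\mathcal G_2\|_{E^*}\le C_M(1+\mathcal E^{1/2}).
\]
Testing with $z_t$ gives
\[
\frac d{dt}\Big((\mathsf Az_t,z_t)+\langle\mathsf Cz,z\rangle-2\langle\mathcal G_2,z\rangle\Big)\le C_M(1+\mathcal E).
\]
The quantities $\|\mathcal G_2\|_{E^*}$, $\|z\|$ and $\|z^l\|_E$ for $l<k$ are estimated by integration in time. All initial values are bounded by Lemma \ref{l:init}(a). Coercivity and Gronwall's lemma give $\mathcal E\le C_M$.

\emph{Step 3: return to $U$.} On $\Sigma$ we have $a^\sharp=0$, and so $\chi^{(l)}=z_1^l|_\Sigma$ for $l>\nu$. Each line $y={\rm const}$ meets $\Sigma$ at most twice. Hence
\[
\int|\varphi'|\,|\chi^{(l)}|^2ds\lesssim\|z_1^l\|^2_{L^2_yL^\infty_s}\le C_M,\qquad \nu<l\le k .
\]
The variation of $U$ at fixed $(s,y)$ is its variation at fixed $(a,y)$ plus $\dot a\,\p_aU$. The former is a linear combination of $\mathsf Mz_t+\mathsf Gz$ and $\mathsf Qz$, with coefficients depending smoothly on $U$. The latter equals $(\dot\chi-z_1)U_x$. As in \eqref{para},
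\[
\p_t^kU(t_0)=U^{[k]}(t_0)+\p_t^k\big(U'(\Phi)\Phi^\sharp\big)\big|_{t=t_0}.
\]
Thus $\p_t^kU$ is the sum of a function bounded in $L^2$ and of terms $\chi^{(l)}\p_t^{k-l}U_x$ with $\nu<l\le k$. The lemma follows from the Cauchy--Schwarz inequality, since $|s|^{2r}\lesssim|\varphi'|$.
\end{proof}

\begin{lemma}\label{l:holder}
We have $\|U\|_{C^\sigma(Q),\,n+1}\le C_0$.
\end{lemma}

\begin{proof}
Let $U^0$ be the Taylor polynomial of $U$ of degree $k-1$ at $t=0$. Its coefficients are uniformly Lipschitz. Extend $g=\p_t^{n-2}(U-U^0)$ by zero for $t<0$. The bound on $\cN_n$ gives
\[
\|g_s\|_{L^2_s}\le C_M,\qquad \|g(\cdot,y)-g(\cdot,y')\|_{L^2_s}\le C_M|y-y'|^{1/r}.
\]
Hence $g$ is bounded by $C_M$ in $C^{2\sigma}(Q)$, uniformly in $t$.

Suppose that $\|w\|_{C^{2\sigma}}\le1$ and that $|w|=\lambda$ at some point. Then $|w|\ge\lambda/2$ on a disc of radius comparable to $\lambda^{2r}$. It follows that
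\[
\|w\|_{C^\sigma}\lesssim\|w\|_{C^{2\sigma}}^{1-\kappa}\,\big\||s|^rw\big\|_{L^1}^{\kappa},\qquad \kappa=\frac1{4r^2+8r+2}.
\]
Apply this to the backward difference $\Delta_\delta^Lg$ in time, of order $L=k-n+2=n-7$ and step $\delta$. By Lemma \ref{l:high},
\[
\|\Delta_\delta^Lg\|_{C^\sigma}\le C_M\delta^{\kappa L}.
\]
Our choice of $n$ gives $\kappa L>3$. By the characterization of H\"older spaces through finite differences (Marchaud's inequality on the half-line $t\le T$), $\p_t^3g$ is bounded by $C_M$ in $C^\sigma(Q)$. So is $\p_t^{n+1}U$. Consequently $\|U\|_{C^\sigma,n+1}\le C_0+\sqrt T\,C_M$.
\end{proof}

\section{Estimation of space derivatives}\label{s4}

\subsection{Derivatives across the field lines}

We need an estimate for one-dimensional systems with a source that is only integrable in space. Let $\mathsf S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{l:1d}
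Let $b(t,s)$ be scalar and let $\cA(t,s)$ be a symmetric $2\times2$ matrix. Assume that both are bounded above and below by positive constants, that $b_t$ and $\cA_t$ are bounded, and that $\int\sup_t|\cA_s|\,ds$ is bounded. If $w$ has compact support in $s$ and
\[
b\cA w_t+\mathsf Sw_s=F_1+F_2,
\]
then, for $T\le1$,
\[
\|w\|_{L^\infty_tL^2_s}+\|w\|_{L^\infty_sL^2_t}\lesssim\|w(0)\|_{L^2}+\|F_1\|_{L^1_sL^2_t}+\|F_2\|_{L^1_tL^2_s}.
\]
\end{lemma}

\begin{proof}
Put $F=F_1+F_2$ and $I=\|w(0)\|^2+\iint|F||w|$. Multiplication by $w$ gives $\|w\|^2_{L^\infty_tL^2_s}\lesssim I$. Multiplication by $\mathsf S\cA w$ gives
\[
\p_s(\cA w\cdot w)+\p_t(b\cA\mathsf S\cA w\cdot w)=\cA_sw\cdot w+\p_t(b\cA\mathsf S\cA)w\cdot w+2F\cdot\mathsf S\cA w .
\]
Integrate in $t$ and use Gronwall's lemma in $s$. The terms at $t=0$ and $t=T$ have already been estimated, so $\|w\|^2_{L^\infty_sL^2_t}\lesssim I$. Young's inequality finishes the proof.
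\end{proof}

The first two equations in \eqref{dyn} are
\[
u_s+\chi_s(\log\varpi)_t+e(\log\varpi)_s=0,\qquad p_s+\rho\tau\cdot(\chi_sv_t+ev_s-\chi_sf)=0 .
\]
Differentiate them in $y$ and recall that $e_y=u_y$. With
\[
\pi=(\log\varpi)_y,\qquad w_1=u_y+e\pi,\qquad w_2=p_y+e\rho\,\tau\cdot v_y,
\]
we obtain
\begin{equation}\label{slow}
\begin{aligned}
\p_sw_2+\chi_s\p_t(\rho\tau\cdot v_y)&=(e\rho\tau)_s\cdot v_y-(e\rho\tau)_y\cdot v_s\\
&\quad+\chi_s\big((\rho\tau)_t\cdot v_y-(\rho\tau)_y\cdot v_t+(\rho\tau\cdot f)_y\big),\\
\p_sw_1+\chi_s\p_t\pi&=e_s\pi-u_y(\log\varpi)_s .
\end{aligned}
\end{equation}
Let
\[
Y=(q_y,\theta_y,DJ),\qquad \alpha_1=\rho|\tau|^2,\qquad \alpha_2=\frac1{\gamma p}+\frac1{|H|^2}.
\]
We have $J^2=(1+\theta^2)/(2q-2p)$. Together with \eqref{kin}, this shows that
\[
\rho\tau\cdot v_y=\alpha_1u_y,\qquad \pi=\alpha_2p_y
\]
modulo linear combinations of the components of $Y$. Solving for $u_y$ and $p_y$ gives
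\begin{equation}\label{Uy}
(\rho\tau\cdot v_y,\ \pi)=\cA w+\mathcal B_0Y,\qquad U_y=\mathcal B_1w+\mathcal B_2Y,
\end{equation}
where the $\mathcal B_i$ are smooth functions of $(U,m,e)$ and
\[
\cA=\frac1{1-e^2\alpha_1\alpha_2}\begin{pmatrix}\alpha_1&-e\alpha_1\alpha_2\\-e\alpha_1\alpha_2&\alpha_2\end{pmatrix}.
\]
This matrix is positive definite for small $R$. By \eqref{low} and Lemma \ref{l:theta}, the coefficients $b=\chi_s$ and $\cA$ satisfy the hypotheses of Lemma \ref{l:1d} with constants $C_0$, uniformly in $y$. Since $DJ=J_t+cJ_s$, Lemma \ref{l:holder} and \eqref{low} give
\[
\|Y\|_{L^2_s,\,n}\le C_M,\qquad \|Y\|_{L^2_s,\,n-1}\le C_0 .
\]

Write \eqref{slow} as
\[
\chi_s\cA w_t+\mathsf Sw_s=F_1+F_2 .
\]
In $F_1$ we put the terms containing a product $U_sU_y$, and those containing $\Theta_y$ without a factor $U_s$. Their coefficients are smooth functions of $t$, $U$, $U_t$, $\Theta$, $e$ and $\chi_s$. By \eqref{low} and Lemmas \ref{l:theta} and \ref{l:holder},
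\[
\|F_1\|_{L^1_s,\,n-1}\le C_0\big(\omega+\|U_y\|_{L^2_s,\,n-1}\big).
\]
Up to coefficients of the same kind, the terms of $F_2$ are
\[
U_y,\quad \chi_{ts}U_y,\quad m_tU_y,\quad e\,m_sU_y,\quad e\,m_yU_s,\quad \cA_tw,\quad \p_t(\mathcal B_0Y).
\]
Lemma \ref{l:theta} gives $|e|_{n-1}=|a_t/\varpi|_{n-1}\le C_Md$. Therefore $|em_s|_{n-1}\le C_M$ and $|em_y|_{n-1}\le C_M\omega$. It follows that
\[
\|F_2\|_{L^2_s,\,n-1}\le C_M\omega .
\]

Apply Lemma \ref{l:1d} to $\p_t^{n-1}w$. The commutator with $\chi_s\cA$ is bounded by $C_M\omega$ in $L^2_{t,s}$, and we add it to the second source. We obtain
\[
\|\p_t^{n-1}w\|_{L^\infty_tL^2_s}+\|\p_t^{n-1}w\|_{L^\infty_sL^2_t}\le C_0\big(\omega+\|U_y\|_{L^2_s,\,n-1}\big)+\sqrt T\,C_M\omega .
\]
On the other hand, \eqref{Uy} gives
\[
\|U_y\|_{L^2_s,\,n-1}\le C_0\big(\omega+\sqrt T\,\|\p_t^{n-1}w\|_{L^\infty_tL^2_s}\big).
\]
For small $T$ these two inequalities imply
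\begin{equation}\label{wbound}
\|U_y\|_{L^2_s,\,n-1}+\sup_s|w|_{n-1}\le C_0\,\omega .
\end{equation}

We can now estimate the frame. By \eqref{pot}, $a_{ty}=-\varpi w_1$, and hence $|a_y|_n\le C_0\omega$. Differentiating the identity $a(t,s,\varphi(s))=a(0,s,\varphi(s))$ gives
\[
\chi_s\varpi+\varphi'a_y=\big(\varpi+\varphi'a_y\big)\big|_{t=0}\qquad\text{on }\Sigma .
\]
By (G1) and Lemma \ref{l:holder}, we conclude that
\begin{equation}\label{frame}
\sup_Q\big(|\chi_s|_n+\omega^{-1}|a_y|_n\big)\le C_0 .
\end{equation}

\subsection{The total pressure and the slope of the field}

\begin{lemma}\label{l:ell}
Let $\overline{\mathcal M}$ be a constant $2\times2$ matrix without real eigenvalues. For smooth $g$ with compact support in $Q$, whose two components take values in a Hilbert space,
\[
\|g_s\|_\cX+\|g_y\|_\cX\le C(\overline{\mathcal M},\sigma)\,\|g_y-\overline{\mathcal M}g_s\|_\cX .
\]
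\end{lemma}

\begin{proof}
The map $g_y-\overline{\mathcal M}g_s\mapsto g_s$ is the Fourier multiplier $\xi_1(\xi_2-\xi_1\overline{\mathcal M})^{-1}$. This symbol is smooth and homogeneous of degree zero. Its $j$th derivative in $\xi_2$ is therefore $O(|\xi_2|^{-j})$, uniformly in $\xi_1$. By Plancherel's theorem in $s$, each dyadic block in $\xi_2$ is a convolution in $y$ with an operator-valued kernel whose $L^1$ norm is uniformly bounded. This estimates the H\"older seminorm of $g_s$. The supremum is controlled by the seminorm because the support is compact.
\end{proof}

The Jacobian matrix $\mathcal M=\p(H_2,J)/\p(q,\theta)$ at fixed $p$ is
\[
\mathcal M=\frac1{|\tau|^2}\begin{pmatrix}\theta J&1/J\\-J^3&\theta J\end{pmatrix}.
\]
Its eigenvalues are $J(\theta\pm i)/|\tau|^2$. Let $\overline{\mathcal M}=\mathcal M(\bar U)$. We solve the first two equations in \eqref{dyn} and the second in \eqref{kin} for $\p_s(p,v)$. We then substitute the expression for $p_s$ into the last equation in \eqref{dyn} and the first in \eqref{kin}. This gives
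\begin{equation}\label{fast}
\p_s(p,v)=G_1U_s+\widetilde F_1,\qquad \p_y(q,\theta)-\overline{\mathcal M}\,\p_s(q,\theta)=G_2U_s+\widetilde F_2 .
\end{equation}
The $G_i$ are smooth functions of $(U,\chi_s,e,me)$ that vanish at $(\bar U,1,0,0)$. The $\widetilde F_i$ are smooth functions of $(t,U,U_t,\Theta,\chi_s)$.

By \eqref{frame} and Lemmas \ref{l:theta} and \ref{l:holder}, $\|\widetilde F_i\|_{\cX,n}\le C_0$. We claim that also
\begin{equation}\label{Gbound}
\|G_i\|_{C^\sigma_yL^\infty_s,\,n}\le C_0 .
\end{equation}
Since $\chi_s$ is independent of $y$, only the argument $me$ needs attention. Lemma \ref{l:theta} gives $|m_y|_n\le C_0(\omega+\e^{-1}1_\Lambda)$. On a segment of length $\lambda$ in the $y$-direction, the increment of $m$ is thus at most $C_0\lambda^{1/r}$. If the segment meets $\Lambda$, we must add $C_0\min(1,\lambda/\e)$. In that case $|e|_n\le C_0(\lambda+\e)^\sigma$ on the segment, because $e$ is H\"older continuous in $y$ and vanishes on $\Sigma$. The increment of $me$ is at most $C_0\lambda^\sigma$ in both cases. This proves \eqref{Gbound}.

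At $t=0$ we have $\chi_s=1$. By \eqref{small0}, the functions $U-\bar U$, $e$ and $me$ are then $O(R)$, with $y$-derivatives that are $O(1)$ uniformly in $R$. Hence
\[
\|G_i\|_{C^\sigma_yL^\infty_{s,t}}\le CR^{1-\sigma}+TC_0,
\]
where $C$ is independent of $R$. Apply $\p_t^n$ to \eqref{fast} and use Lemma \ref{l:ell} with the Hilbert space $L^2(0,T)$. For small $R$ and $T$, the terms $G_i\p_t^nU_s$ are absorbed. The commutators are bounded by a constant times
\[
\|G_i\|_{C^\sigma_yL^\infty_s,\,n}\,\|U_s\|_{\cX,n-1}\le C_0 .
\]
We obtain $\|(U_s,q_y,\theta_y)\|_{\cX,n}\le C_0$. Together with \eqref{wbound} and \eqref{frame}, this proves Proposition \ref{p:main}. \qed

\section{Proof of the main results}\label{s5}

\subsection{Existence}

Take $M$ larger than $C_*$ and than the initial value of $\cN_n$. By Proposition \ref{p:main} and continuity in $T$, the bound $\cN_n\le C_*$ holds as long as the smooth localized solution exists and $T\le T(M)$.

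We check that the solution exists on all of $[0,T(M)]$. Fix $\e$. Then $\Theta$ is Lipschitz, while $U$, $U_t$ and $e$ are H\"older continuous, with bounds that do not deteriorate in time. At fixed $t$, write \eqref{fast} in the variables $(x,y)$ and eliminate $\p_x(p,v)$. We obtain a first-order elliptic system for $(q,\theta)$ with H\"older continuous coefficients and right-hand side. The Schauder estimate \cite{DN} bounds $\nabla(q,\theta)$, and hence $U_x$ and $Y$. Then \eqref{Uy} and \eqref{wbound} bound $U_y$. The Lipschitz norm thus stays finite, and the solution continues.

Cover $\Gamma_0$ by finitely many balls $B_{R/8}(P)$, with all the tangency points among the centres. Away from $\Gamma_0$ the approximate data are smooth and independent of $\e$. By finite propagation speed and local uniqueness, the local solutions fit together. They give a smooth solution of the approximate problem on $[0,T]\times\mathbb T^2$, where $T$ is independent of $\e$ and depends only on the quantities listed in Theorem \ref{t1}.

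Let $\e\to0$ along a subsequence. In each chart $U$, $\chi$, $h$ and $a$ converge uniformly. The function $\Theta=\widehat\Theta(a,y)$ converges boundedly off $\Sigma$. In the part of the chart where the cut-offs have no effect, $m$ tends to the transported initial value and $f\to0$. The gradients of $U$ are bounded in $L^{1+\delta}$ for some $\delta>0$, so they converge weakly. We may therefore pass to the limit in \eqref{mhd} and in the conservation laws. The limit inherits the bounds on $\cN_n$ and those of Lemma \ref{l:holder}, with $\omega=|y|^{1/r-1}$. It is a regular solution and satisfies (ii).

The functions $\psi$ and $a$ are constant along every integral curve of $v$, and $(a,\psi)$ determines the position. Hence $v$ has a unique flow, which consists of homeomorphisms and transports $S$. The curve $\Gamma(t)$ is parametrized by $\big(\chi(t,s),h(t,s,\varphi(s))\big)$. It is a Lipschitz graph because $\frac12\le\chi_s\le2$.

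Finally, \eqref{Uy} and \eqref{wbound} show that $U_y$ is the sum of a function bounded by $C\omega$ and a function bounded in $L^2_s$. Also, $U$ is $C^{1/2}$ in $s$ and Lipschitz in $t$. Averaging over an $s$-interval of length $\lambda=|y-y'|$ gives
\[
|U(s,y)-U(s,y')|\lesssim\lambda^{1/2}+\lambda^{1/r}.
\]
This proves (i).

\subsection{Uniqueness}

Let the superscript $0$ refer to the solution just constructed, and the superscript $1$ to another regular solution. Write $\delta g=g^1-g^0$. It suffices to prove that if the solutions agree at a time $t_0$, then they agree near each point $(t_0,\bx_0)$ for $t>t_0$. If $H(t_0,\bx_0)=0$, both solutions are Lipschitz near that point and this is classical. Otherwise we use the coordinates $(t,x,y)$ of Section \ref{ss:flux}, each solution with its own flux function. In this subsection $\p_t$ is again taken at fixed $(x,y)$.

For both solutions, $U$ is continuous and $U_t,U_x\in L^\infty_{t,y}L^2_x$. The label $a$ is $C^1$ in $(t,x)$, and we choose $a^1=a^0$ at $t_0$. The continuity equation gives $m^0=\widehat m(a^0,y)$ and $m^1=\widehat m(a^1,y)$ with the same function $\widehat m$. Uniformly in $y$, this function is Lipschitz in $a$ apart from at most two jumps.

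In the charts put $V=\chi_t\circ\chi^{-1}$. Elsewhere the solution $0$ is smooth, and we let $V$ be the constant $u^0(t_0,\bx_0)$. Set
\[
Z=\p_t+V\p_x,\qquad e=u^0-V .
\]
Then $V$ is Lipschitz and $e$ is small. The functions $ZU^0$ and $Z^2U^0$ are bounded, and $\p_xZU^0\in L^\infty_{t,y}L^2_x$. The function $Za^0=-e\varpi^0$ is Lipschitz in $x$ and vanishes at the jumps of $m^0$. It follows that
\begin{equation}\label{thin}
|e|\,|\delta m|\lesssim|\delta a|\quad\text{everywhere},\qquad |e|\lesssim|\delta a|\quad\text{at the jumps of }m^1 .
\end{equation}

Now let $\Phi=(a,h)$ and $F=(a_t,a_x,h_t,h_x,h_y)$. The vector $F$ is a smooth invertible function of $U$. Put
\[
\cT=\tfrac12a_x|v|^2,\qquad v=\Big(-\frac{a_t}{a_x},\ h_t-\frac{a_th_x}{a_x}\Big),\qquad \cW=\frac{a_x^\gamma h_y^{1-\gamma}}{\gamma-1}+\frac{1+h_x^2}{2h_y}.
\]
For $L=\cT$ or $L=\cW$ write $L_i=\p L/\p(\p_i\Phi)$, and sum over $i\in\{t,x,y\}$. A computation using \eqref{kin} shows that the momentum equations are
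\[
m\,\p_i\cT_i=\p_i\cW_i,\qquad \p_i\cT_i=(-\tau\cdot Dv,\ \varpi Dv_2).
\]
Let $Z^i$ be the components of $Z$, and define
\[
L_{\rm rel}=\delta L-L'(F^0)\delta F,\qquad \cJ_L^i=\delta L_i\cdot Z\delta\Phi-Z^iL_{\rm rel}.
\]
The chain rule gives
\[
ZL_{\rm rel}=\delta L'\cdot Z\delta F+\big(\delta L'-L''(F^0)\delta F\big)\cdot ZF^0 .
\]
Since $ZF^0$ and $\nabla V$ are bounded, it follows that $\p_i\delta L_i\cdot Z\delta\Phi=\p_i\cJ^i_L+O(|\delta F|^2)$. The only $y$-derivative involved is that of $\delta q\,Z\delta h$. It is legitimate because $q_y\in L^2$ by \eqref{dyn}, and $\p_yZ\delta h=Z\delta J$. Subtracting the equations and multiplying by $Z\delta\Phi$, we get
\begin{equation}\label{rel}
\p_i\big(m^1\cJ_\cT^i-\cJ_\cW^i\big)=\widehat m_a(a^1,y)\,\p_ia^1\,\cJ^i_\cT-\delta m\,\p_i\cT^0_i\cdot Z\delta\Phi+O(|\delta F|^2).
\end{equation}
Here $\widehat m_a$ is a measure. We call a term \emph{harmless} if, on each $x$-interval of length bounded below, the integral of its absolute value is at most $C\int(|\delta F|^2+|\delta\Phi|^2)dx$. Note that $\|\delta\Phi\|_{L^\infty_x}$ is bounded by the square root of this integral.

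\emph{The first term in \eqref{rel} is harmless.} Write $\cT_i=(\cT_i^a,\cT_i^h)$. We have
\[
\p_ia\,\cT_i^a=\cT,\qquad \cT_i^h\,\p_i=\varpi v_2D,\qquad Da=0 .
\]
With $D^0=\p_t+u^0\p_x$, these identities give
\[
\p_ia^1\,\delta\cT^a_i=\cT_{\rm rel}+\varpi^0v_2^0D^0\delta h,\qquad \p_ia^1\,\delta\cT^h_i=-\varpi^0v_2^0D^0a^1 .
\]
Since $D^0\delta a=D^0a^1$, the expression $\p_ia^1\cJ^i_\cT$ vanishes if $Z$ is replaced by $D^0$. But $Z=D^0-e\p_x$, so this expression is $O(|e||\delta F|^2)$. By \eqref{thin}, a jump of $m^1$ contributes at most
\[
C\|\delta a\|_{L^\infty_x}\|\delta F\|^2_{L^\infty_x}\lesssim\|\delta a\|_{L^\infty_x}\|\delta F\|_{L^2_x}.
\]
Here we used that $\delta F$ is bounded in $H^1_x$. The absolutely continuous part of $\widehat m_a$ contributes $O(|\delta F|^2)$.

\emph{The second term is a divergence plus harmless terms.} We have
\[
\p_i\cT^0_i=\varpi^0\mathbf b+O(|e||v^0_x|),\qquad \mathbf b=\big(-\tau^0\cdot Zv^0/\varpi^0,\ Zv_2^0\big).
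\]
The error contributes a harmless term by \eqref{thin}. Let $\mathfrak m=\int_{a^0}^{a^1}\widehat m\,da$. Then $\mathfrak m=O(|\delta a|)$, and
\[
\varpi^0\delta m=\mathfrak m_x-m^1\delta\varpi,\qquad Z\mathfrak m=m^1Z\delta a+\delta m\,Za^0=O(|\delta F|+|\delta a|).
\]
Moreover,
\[
\mathfrak m_xZ\delta\Phi-(Z\mathfrak m)\,\delta\Phi_x=\p_x(\mathfrak m\,\delta\Phi_t)-\p_t(\mathfrak m\,\delta\Phi_x).
\]
Since $\mathbf b_t,\mathbf b_x\in L^\infty_{t,y}L^2_x$, we conclude that, modulo harmless terms,
\[
\delta m\,\p_i\cT^0_i\cdot Z\delta\Phi=\p_x(\mathfrak m\,\mathbf b\cdot\delta\Phi_t)-\p_t(\mathfrak m\,\mathbf b\cdot\delta\Phi_x).
\]

It follows that for every constant $\lambda$ the current
\[
\cJ=m^1\cJ_\cT-\cJ_\cW+\big(\lambda|\delta\Phi|^2-\mathfrak m\,\mathbf b\cdot\delta\Phi_x,\ \ \mathfrak m\,\mathbf b\cdot\delta\Phi_t,\ \ 0\big)
\]
has a harmless divergence. We check that its time component is positive. Regard $\cT$ as a function of $(Z\Phi,\Phi_x)$. The quadratic part of $\cJ^t_\cT$ is
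\[
\tfrac12\cT_{Z\Phi,Z\Phi}[Z\delta\Phi,Z\delta\Phi]-\tfrac12\cT_{\Phi_x,\Phi_x}[\delta\Phi_x,\delta\Phi_x].
\]
The first form is positive definite. The second is $O(|e|)$, because $\cT$ is linear in $\Phi_x$ when $Za=0$. Also $-\cJ^t_\cW=\cW_{\rm rel}$, and the Hessian of $\cW$ in $(a_x,h_x,h_y)$ is positive definite. By continuity, $\delta F$ is small for $t$ close to $t_0$. Thus, if $R$ was chosen small enough and $\lambda$ is large,
\[
\cJ^t\asymp|\delta F|^2+|\delta\Phi|^2,\qquad |\cJ^x|+|\cJ^y|\lesssim\cJ^t .
\]
Integrate $\p_i\cJ^i$ over a square in $(x,y)$ whose sides move inwards at a large constant speed. Stop before the square has lost half its width. The boundary terms have the favourable sign, and Gronwall's lemma gives $\delta\Phi=0$. This completes the proof of Theorem \ref{t1}. \qed

\subsection{Proof of Theorem \ref{t2}}

We return to the coordinates $(t,s,y)$ in the chart centred at $P$. The particle $P(t)$ stays at $s=y=0$, so $P''(t)=v_t(t,0,0)$. By Lemma \ref{l:holder}, $v_t$ is continuous. For small $\lambda>0$, integrate
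\[
p_s=-\rho\,\tau\cdot(\chi_sv_t+ev_s)
\]
over $0<s<\lambda$ on the two lines $y=0$ and $y=\varphi(\lambda)$. These segments lie on opposite sides of $\Sigma$. On both of them $|e|\lesssim d\lesssim\lambda$, so the term $ev_s$ contributes $O(\lambda^{3/2})$. Subtracting the two identities gives
\begin{multline*}
\big|p(\lambda,\varphi(\lambda))-p(\lambda,0)\big|+\big|p(0,\varphi(\lambda))-p(0,0)\big|\\
\ge\big|[\rho]\,\tau\cdot P''(t)\big|\int_0^\lambda\chi_s\,ds-o(\lambda)\gtrsim\lambda .
\end{multline*}
In each difference the two points are at distance comparable to $|\varphi(\lambda)|\asymp\lambda^{r}$. This proves the first assertion.

For the example, take a constant state at rest with field $\bar H\neq0$, a circle $\Gamma_0$, and a tangency point $P$. Consider data for which $U_0$ equals this state near $\Gamma_0$ and is close to it in a sufficiently high $C^j$ norm. Let $S_0$ be piecewise constant with a bounded jump. The time $T$ and all the estimates above are uniform for such data.

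First let the jump be zero. A fast magnetoacoustic wave whose wave vector is oblique to $\bar H$ has $\bar H\cdot\p_tv\ne0$. Let $\mathbf g\neq0$ be its group velocity, and choose $t_1\in(0,T)$ with $P-t_1\mathbf g\notin\Gamma_0$. Take a high-frequency packet of this wave, supported initially in a small ball around $P-t_1\mathbf g$, with its magnetic part written as a curl. By geometric optics, the corresponding solution of the linearized equations has $\bar H\cdot\p_tv(t_1,P)\ne0$ for a suitable phase. A small multiple of these data therefore gives a smooth solution of \eqref{mhd} with $H\cdot P''(t_1)\neq0$.

Now keep this $U_0$ and let the entropy jump be nonzero and tend to zero. By the uniform estimates and uniqueness, the solutions converge uniformly to the smooth one. The trajectories $P(\cdot)$ are bounded in $C^3$, so they converge in $C^2$. Hence $H\cdot P''(t_1)\ne0$ for every sufficiently small jump. \qed

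\appendix
\section{Three-dimensional perturbations of equilibria in a gravitational field}

When the field is tangent to the whole interface, the magnetic Rayleigh--Taylor instability is classical \cite{KS}. We show that in 3D one line of tangency is enough to produce unbounded growth rates.

Let the domain be $\mathcal D=\mathbb T\times(-1,1)\times\mathbb T$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let gravity be $(0,-g,0)$, $g>0$. Let $\rho(x_2)>0$ be smooth up to $x_2=0$ from each side. Let $p(x_2)>0$ be continuous, with $p'=-g\rho$. Let
\[
H=(\p_2\psi,-\p_1\psi,0)\neq0,
\]
where $\psi(x_1,x_2)$ is harmonic and $H_2(0,0)=0$. An example is $\psi=e^{-x_2}\cos x_1$. This is a static equilibrium with a contact discontinuity at $x_2=0$. The field is tangent to the interface along the $x_3$-axis. Write $[\rho]=\rho(0+)-\rho(0-)$. The Rayleigh--Taylor sign condition is $[\rho]<0$.

The linearized equation for a displacement $\xi$ that vanishes at $x_2=\pm1$ is $\xi_{tt}+\mathcal K\xi=F$. Here $\mathcal K$ is the operator in $L^2(\rho\,d\bx)$ associated with the form \cite{BFKK}
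\[
W(\xi)=\int_{\mathcal D}\Big(|\operatorname{curl}(\xi\times H)|^2+\gamma p(\dv\xi)^2-2g\rho\,\xi_2\dv\xi-g\rho'\xi_2^2\Big)-g[\rho]\int_{x_2=0}\xi_2^2 .
\]

This form is closable and bounded below on each Fourier mode $k$ in $x_3$. To see this, put $\mathbf Q=\operatorname{curl}(\xi\times H)$ and write
\[
(\xi_1,\xi_2)=\alpha\,(H_1,H_2)+\beta\,\nabla\psi/|H|^2 .
\]
Then $\|\nabla\beta\|+\|H\cdot\nabla\alpha\|\le C_k(\|\mathbf Q\|+\|\dv\xi\|+\|\xi\|)$. The trace of $\beta$ is estimated in the usual way. Integrating $\dv(\alpha^2H_2H)$ over $x_2>0$ gives
\[
\int_{x_2=0}\alpha^2H_2^2\lesssim\|\alpha\|\big(\|\alpha\|+\|H\cdot\nabla\alpha\|\big).
\]
So the interface term has relative bound zero. Thus $\mathcal K$ is self-adjoint on each mode, and we solve the equation mode by mode with zero initial data.

\begin{proposition}
Let $T>0$. If $[\rho]\le0$, then $\|\xi(T)\|_{L^2}\le C\|F\|_{L^2((0,T)\times\mathcal D)}$, uniformly over all modes. If $[\rho]>0$, there are no $j$ and $C$ such that $\|\xi(T)\|_{L^2}\le C\|F\|_{H^j((0,T)\times\mathcal D)}$ holds for all modes and all $F\in C_c^\infty((0,T)\times\mathcal D)$.
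\end{proposition}

\begin{proof}
If $[\rho]\le0$, then $W(\xi)\ge-C\|\xi\|^2$ with $C$ independent of $k$. The estimate follows from the spectral theorem.

Let $[\rho]>0$ and normalize $\psi(0,0)=0$. Take $b\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $L=\lambda k^{-1/2}$, where $\lambda$ is a large constant. Near the $x_3$-axis define
\[
\xi^k=b(x_1/L)\,\big(0,\ b(k\psi)\cos kx_3,\ -\p_2\psi\;b'(k\psi)\sin kx_3\big),
\]
and extend it by zero. Then $\dv\xi^k=0$ and $\|\xi^k\|^2\asymp L/k$. Since $H\cdot\nabla\psi=0$,
\[
\|\operatorname{curl}(\xi^k\times H)\|^2\lesssim(kL)^{-1}=\lambda^{-1}k^{-1/2}.
\]
On the other hand, $|\psi(x_1,0)|\lesssim x_1^2$, and so $\int_{x_2=0}(\xi_2^k)^2\gtrsim k^{-1/2}$. For $\lambda$ large and then $k$ large, we get
\[
W(\xi^k)\le-ck\|\xi^k\|^2 .
\]

Normalize $\xi^k$ in $L^2(\rho\,d\bx)$ and let $\mu_k$ be its spectral measure. The mean of $\mu_k$ is at most $-ck$. By Jensen's inequality, $\int\varsigma_-^{\,l}\,d\mu_k(\varsigma)\ge(ck)^l$ for every $l\ge1$, where $\varsigma_-=\max(-\varsigma,0)$. Take $F=\vartheta(t)\xi^k$, with $0\le\vartheta\in C_c^\infty(0,T/2)$ and $\int\vartheta=1$. For $t\ge0$ and real $\varsigma$,
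\[
\frac{\sin(t\sqrt\varsigma)}{\sqrt\varsigma}\ge\frac{t^{2l+1}\varsigma_-^{\,l}}{(2l+1)!}-t .
\]
Duhamel's formula therefore gives $(\xi(T),\xi^k)_\rho\ge c_lk^l-T$ for every $l$. Each Sobolev norm of $F$ grows only polynomially in $k$, so no estimate of the stated form can hold.
\end{proof}

\end{document}
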